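# A convex disc with no periodic densest packing and no periodic thinnest covering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a convex disc in the plane, with analytic boundary and arbitrarily close to a circle, such that no densest packing and no thinnest covering by congruent copies is invariant under a nonzero translation. We also prove that it is undecidable whether the packing density of a rational convex polygon reaches a given rational number, and likewise for covering density. The proof adapts the Delaunay area method that Hales and Kusner used for the regular pentagon. It uses no computer calculation.

## 1. Introduction

A *convex disc* is a compact convex subset of $\mathbb R^2$ with nonempty interior. We write $|K|$ for area and $B$ for the closed unit disc.

Packings and coverings consist of congruent copies of $K$ and are locally finite. Reflections are allowed. Our optimal arrangements use none, so the results also hold if reflections are forbidden. *Density* means upper density for packings and lower density for coverings, measured in $RB$ as $R\to\infty$. The optimal values are $\delta(K)$ and $\vartheta(K)$. A *period* of an arrangement is a nonzero translation that preserves it.

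Periodic arrangements approach $\delta(K)$ and $\vartheta(K)$ arbitrarily closely. The question is whether they attain these values:

> Does every convex disc have a periodic densest packing? Does it have a periodic thinnest covering?

See [2, Chapter 1] for background.

### Previous results

For convex discs the known results are affirmative.

- L. Fejes Tóth [4] proved that every centrally symmetric convex disc has a densest packing that is a lattice packing.
- Rao's computer-assisted completion of the classification of convex tiles [9] shows that a convex disc that tiles the plane can tile it periodically.
- Hales and Kusner [6] proved that a double lattice is a densest packing of regular pentagons.
- Kallus and Kusner [7] proved that, outside exceptional cases, an isolated optimal double lattice packing of a convex polygon is locally optimal among all packings.

The known negative results in the plane give up convexity or use several shapes. Schmitt [10] constructed nonconvex discs with no periodic densest packing, and the nonconvex "hat" [11] tiles only nonperiodically. Ammann found an aperiodic set of three convex polygons (see [5]). For undecidability of tiling by sets of convex prototiles, see [13].

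To my knowledge, both questions were open for a single convex disc. We answer both negatively.

### New results

**Theorem 1.** Arbitrarily close to $B$ there is a convex disc $K$, with real-analytic boundary of positive curvature, such that no packing of density $\delta(K)$ and no covering of density $\vartheta(K)$ has a period. There is also a convex polygon with rational vertices that has the packing property, and one that has the covering property.

Thus periodicity in Fejes Tóth's theorem can be destroyed by an arbitrarily small departure from central symmetry.

**Theorem 2.** No algorithm decides, given a convex polygon $C$ with rational vertices and a rational number $r$, whether $\delta(C)\ge r$. The same holds for the question whether $\vartheta(C)\le r$.

Both theorems follow from the fact that one convex disc can simulate any set of Wang tiles. A *Wang set* $\Sigma$ is a finite set of unit squares with coloured edges. A *$\Sigma$-tiling* is a map $\mathbb Z^2\to\Sigma$ in which adjacent colours match. We assume throughout that some legal $2\times2$ block exists, since otherwise there is trivially no tiling.

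**Theorem 3.** For every Wang set $\Sigma$ there are a convex disc $K$, convex polygons $Q\subset K\subset P$ with rational vertices, and positive rationals $a,b$ with the following properties.

1. For $C\in\{K,P\}$ we have $\delta(C)\le |C|/a$, with equality if and only if a $\Sigma$-tiling exists. If a packing of density $|C|/a$ has a period, then some $\Sigma$-tiling has a period.
2. For $C\in\{K,Q\}$ we have $\vartheta(C)\ge |C|/b$, with equality if and only if a $\Sigma$-tiling exists. If a covering of density $|C|/b$ has a period, then some $\Sigma$-tiling has a period.

The disc $K$ can be taken analytic, of positive curvature, and arbitrarily close to $B$. Suitable $P,Q,a,b$ can be computed from $\Sigma$.

### Method

Hales and Kusner turn a density problem into area inequalities for the Delaunay triangles of the centres. They add correction terms that cancel in the total, and let deficient triangles borrow area inside small clusters. The equality case then determines the packing.

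In Section 2 we apply this scheme to all nearly circular discs, for packings and coverings together. Equality forces a tiling by extremal hexagons of the disc. Section 3 encodes a Wang set in nearly regular hexagons of equal area. Section 4 builds a disc whose extremal hexagons are exactly the prescribed ones. The different Wang tiles are then represented by different rotations of one disc.

## 2. Delaunay triangles and nearly circular discs

Let $a(K)$ be the least area of a convex polygon with at most six sides containing $K$. Let $b(K)$ be the greatest area of such a polygon contained in $K$. Polygons attaining these values are the *minimal* and *maximal hexagons* of $K$. For a circular disc they are exactly the circumscribed and inscribed regular hexagons.

**Theorem 4.** There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose $K$ lies between two concentric circular discs whose radii have ratio at most $1+\varepsilon_0$. Then
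$$\delta(K)\le |K|/a(K),\qquad \vartheta(K)\ge |K|/b(K).$$
Moreover, let $\mathbf p\in\mathbb R^2$, possibly zero. If there are $\mathbf p$-invariant packings whose densities tend to $|K|/a(K)$, then there is a $\mathbf p$-invariant tiling by congruent copies of minimal hexagons of $K$. The same holds for coverings, with $b(K)$ and maximal hexagons.

The two inequalities are due to L. Fejes Tóth [4] and G. Fejes Tóth [3], respectively. We need the statement about equality, and we prove the whole theorem directly.

We treat both problems at once, after scaling as follows.

| | Packing | Covering |
|---|---|---|
| Sign $\sigma$ | $+1$ | $-1$ |
| Normalisation | $B\subset K\subset(1+\varepsilon)B$ | $(1-\varepsilon)B\subset K\subset B$ |
| $A$ | $a(K)$ | $b(K)$ |
| Side $s$ of the model equilateral triangle | $2$ | $\sqrt3$ |
| Its area $\Delta$ | $\sqrt3$ | $3\sqrt3/4$ |

In both cases $A=2\Delta+O(\varepsilon)$, so we may assume $A\ge2$. All implied constants in the next proposition and its proof are absolute.

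**Proposition 5.** Let $\varepsilon$ be sufficiently small. Consider a nonempty packing or covering that is invariant under a lattice $\Gamma$ of covolume $D$ and has $N$ orbits of copies. Then
$$E:=\sigma(D-NA)\ge0 .$$
Furthermore, there is a $\Gamma$-invariant packing of convex hexagons $W$ such that:

1. Each $W$ contains a copy of $K$ if $\sigma=1$, and is contained in a copy of $K$ if $\sigma=-1$.
2. Each $W$ lies between concentric discs of radii $1/2$ and $5/4$.
3. Summing over orbits,
$$\Big(D-\sum|W|\Big)+\sum\big||W|-A\big|=O(E).$$

*Proof.* All choices below are made $\Gamma$-equivariantly. All global sums and counts are over $\Gamma$-orbits.

**Step 1: the triangulation.** For each copy choose an isometry carrying $K$ to it, and call the image of the origin its *centre*.

In a packing, the centres have mutual distances at least $2$. Add orbits of points while preserving this property until no more can be added. Call the resulting set $X$, and call the added points *exceptional*.

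In a covering, let $X$ be the set of centres. Call a point *exceptional* if it is the centre of more than one copy.

In both cases a nonexceptional point $v$ is the centre of exactly one copy $K_v$. If $X$ has $n$ points, of which $n_e$ are exceptional, then
$$\sigma(n-N)=|n-N|\ge n_e. \tag{1}$$

Take a Delaunay triangulation of $X$. Summing angles shows that it has $2n$ triangles. In the packing case all sides are at least $2$ and all circumradii are at most $2$. In the covering case all circumradii are at most $1$. Write $o_T$ for the circumcentre of a triangle $T$, and $V_v$ for the Voronoi cell of $v$.

Fix a small absolute constant $\eta>0$. It is chosen before $\varepsilon$. We use three terms:

- A triangle is *regular* if each side differs from $s$ by less than $\eta$.
- A point of $X$ is *tame* if it is nonexceptional and all triangles at it are regular.
- A point is *good* if it and all its neighbours are tame. Otherwise it is *bad*.

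The triangles around a tame point form a small perturbation of a vertex star in the triangular lattice of side $s$. Comparison with that lattice gives the following facts for small $\eta$.

- **(G1)** A tame point has six neighbours, and its Voronoi cell is close to a regular hexagon of inradius $s/2$. No point is a vertex of more than six regular triangles.
- **(G2)** If $v$ is good, every point of $X$ other than $v$ and its neighbours is farther than $3s/2$ from $v$. The lattice value is $\sqrt3\,s$.
- **(G3)** If the vertices of $T$ are tame, every other point of $X$ is farther than $s$ from $o_T$. The lattice value is $2s/\sqrt3$.

Let $n_i$ count the irregular triangles and $n_b$ the bad points. At most $3n_i+n_e$ points are not tame. By (G1), each has at most six tame neighbours. Hence
$$n_b\le 7(3n_i+n_e). \tag{2}$$

**Step 2: irregular triangles have a surplus.** We claim that there is $c=c(\eta)\in(0,1]$ such that
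$$\sum_{T\text{ irregular}}\sigma(|T|-\Delta)\ge c\,n_i. \tag{3}$$

A triangle in a unit disc has area at most $3\sqrt3/4$, with equality only for the inscribed equilateral triangle. Compactness gives (3) for coverings.

For packings, the law of sines shows that all angles are at least $\pi/6$. The largest angle $\gamma$ therefore lies in $[\pi/3,2\pi/3]$, and
$$|T|\ge2\sin\gamma\ge\sqrt3 .$$
Equality holds only for side lengths $(2,2,2)$ and $(2,2,2\sqrt3)$. Call $T$ *flat* if its sides differ from the second triple by less than $\eta$. By compactness there is $c>0$ such that every triangle that is neither regular nor flat has area at least $\Delta+4c$.

As in [6], attach each flat triangle to its neighbour across its longest side. That neighbour is not regular, because the common side is too long. It is not flat, because the two angles opposite a Delaunay edge sum to at most $\pi$. The irregular triangles thus fall into clusters of at most four, each with total surplus at least $4c$. This proves (3).

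**Step 3: moving the surplus to the bad points.** Let $T$ have circumradius $r$, angle $\alpha$ at $v$, and other angles $\beta,\gamma$. The quadrilateral formed by $v$, the midpoints of the two sides at $v$, and $o_T$ has signed area
$$\kappa(T,v)=\frac{r^2}{4}(\sin2\beta+\sin2\gamma)=\frac{r^2}{2}\sin\alpha\cos(\beta-\gamma).$$
These numbers sum to $|T|$ over the corners of $T$, and to $|V_v|$ over the corners at $v$.

Suppose $T$ is regular. In the covering case $\kappa\le\frac12\sin\alpha$. In the packing case the ray from $v$ to $o_T$ splits $\alpha$ into positive angles $\alpha_1,\alpha_2$. Since the half-sides have length at least $1$,
$$\kappa\ge\tfrac12(\tan\alpha_1+\tan\alpha_2)\ge\tan(\alpha/2).$$

Put $\lambda=2/3$ for packings and $\lambda=1/4$ for coverings. For every corner define
$$x(T,v)=\sigma\Big(\kappa(T,v)-\frac\Delta3-\lambda\Big(\alpha-\frac\pi3\Big)\Big).$$
The function $\tan(\alpha/2)$ is convex and $\frac12\sin\alpha$ is concave. Comparing each with its tangent at $\pi/3$ shows that $x(T,v)\ge0$ when $T$ is regular.

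With $\mu=(\Delta-\lambda\pi)/3$, we have
$$\sum_{v\in T}x(T,v)=\sigma(|T|-\Delta),\qquad 
\sum_{T\ni v}x(T,v)=\sigma\big(|V_v|-2\Delta+\mu(6-\deg v)\big).$$
The numbers $6-\deg v$ sum to zero and vanish at good points. They therefore sum to zero over the bad points. Every vertex of an irregular triangle is bad, so summing $x$ over the corners at bad points and using (3) gives
$$\sum_{v\text{ bad}}\sigma(|V_v|-2\Delta)\ge c\,n_i. \tag{4}$$

**Step 4: adapting the cells to $K$.** We construct numbers $w_v$ satisfying
$$\sigma\Big(D-\sum_v w_v\Big)\ge0,\qquad \sigma(w_v-|V_v|)\ge-O(\sqrt\varepsilon). \tag{5}$$
For good $v$, the number $w_v$ will be the area of a convex hexagon $W_v$. These hexagons will have disjoint interiors and satisfy properties 1 and 2.

*Packings.* Choose a line for each unordered pair $u,v\in X$. If both points are nonexceptional and $|u-v|<2+2\varepsilon$, take a line separating $K_u$ from $K_v$. Otherwise take the perpendicular bisector. Let $W_v$ be the intersection, over all $u\ne v$, of the resulting half-planes containing $v$. Put $w_v=|W_v|$. These cells have disjoint interiors, which gives the first inequality in (5).

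A half-plane of the first kind has the form $(y-v)\cdot\nu\le t$, with $|\nu|=1$. Its boundary separates the unit discs at $v$ and $u$, so $t\ge1$ and $(u-v)\cdot\nu\ge t+1$. Hence
$$1\le t\le1+2\varepsilon,\qquad \Big|\nu-\frac{u-v}{|u-v|}\Big|\le\sqrt{2\varepsilon}.$$
Since $V_v\subset v+2B$, every $y\in V_v$ satisfies
$$(y-v)\cdot\nu\le 1+\varepsilon+2\sqrt{2\varepsilon}\le(1+4\sqrt\varepsilon)\,t.$$
So $W_v$ contains $V_v$ shrunk about $v$ by the factor $(1+4\sqrt\varepsilon)^{-1}$. This gives the second inequality in (5).

If $v$ is good, the six lines belonging to its neighbours bound a hexagon containing $K_v$. This hexagon is close to a regular hexagon of inradius $1$, so it lies in $v+\frac54B$. By (G2), all other lines for $v$ are bisectors at distance more than $3/2$ from $v$. Thus the hexagon is $W_v$.

*Coverings.* We choose a point $q_T$ for each triangle. If $T$ has no good vertex, put $q_T=o_T$.

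Suppose $T=v_1v_2v_3$ has a good vertex, so that all its vertices are tame. We claim that there is a point
$$q_T\in K_{v_1}\cap K_{v_2}\cap K_{v_3}\quad\text{with}\quad |q_T-o_T|\le3\varepsilon .$$
If the circumradius $r$ is at most $1-\varepsilon$, take $o_T$.

Otherwise, shrink $T$ by the factor $1/2$ about $o_T$, obtaining $T'=v_1'v_2'v_3'$. By (G3), no other copy meets $T'$, so the three sets $K_{v_j}$ cover $T'$. Also $v_j'\in K_{v_j}$. Each point of the side $v_j'v_k'$ is within $0.95$ of $v_j$ or $v_k$, since the bound for the model triangle is $\sqrt{13}/4<0.91$. That side therefore lies in $K_{v_j}\cup K_{v_k}$.

These are the hypotheses of the Knaster–Kuratowski–Mazurkiewicz lemma, which gives a point $q_T$ common to the three sets. The unit vectors $(o_T-v_j)/r$ make mutual angles close to $2\pi/3$. One of them therefore has inner product at least $|q_T-o_T|/3$ with $q_T-o_T$. For that $j$,
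$$1\ge|q_T-v_j|\ge r+|q_T-o_T|/3 .$$
Since $r>1-\varepsilon$, the claim follows.

Let $W_v$ be the closed polygon through the points $q_T$, for $T\ni v$, in counterclockwise order of the triangles. Let $w_v$ be its signed area. The polygon arises from $V_v$ by moving at most six vertices, each by at most $3\varepsilon$. Hence $w_v=|V_v|+O(\varepsilon)$.

Let $T$ and $S$ lie to the left and right of a directed edge $vu$. Writing brackets for signed triangle areas,
$$[v,q_S,q_T]+[u,q_T,q_S]=[v,u,q_T]+[u,v,q_S].$$
Summing over edges gives $\sum w_v=\sum|T|=D$. This proves (5).

For good $v$, the polygon $W_v$ is a convex hexagon close to $V_v$, and it is contained in $K_v$. Hexagons at adjacent good points lie on opposite sides of a common side. Hexagons at nonadjacent good points are disjoint by (G2).

**Step 5: summation.** For good $v$, the definition of $A$ gives $\sigma(w_v-A)\ge0$. By (1),
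$$E=\sigma\Big(D-\sum w_v\Big)+A|n-N|+\sum_{\rm good}|w_v-A|+\sum_{\rm bad}\sigma(w_v-A).$$
By (4) and (5), the last sum is at least $c\,n_i-O(\sqrt\varepsilon)\,n_b$. By (1), (2) and $A\ge2$,
$$\tfrac12A|n-N|+c\,n_i\ge c\,n_b/21 .$$
For sufficiently small $\varepsilon$ we conclude that
$$E\ge\tfrac12A|n-N|+\sum_{\rm good}|w_v-A|+\frac{c}{42}\,n_b\ge0. \tag{6}$$

Finally,
$$D-\sum_{\rm good}w_v=(D-NA)+(N-n)A+n_bA+\sum_{\rm good}(A-w_v).$$
Each term on the right is $O(E)$ by (6). So the hexagons at the good points satisfy property 3. ∎

*Proof of Theorem 4.* Take a $\mathbf p$-invariant arrangement of density $\rho|K|$, where we may assume $0<\rho<\infty$. Choose its centres $\mathbf p$-equivariantly, and choose coordinates in which $\mathbf p$ is horizontal.

Let $L$ be large, and a multiple of $|\mathbf p|$ if $\mathbf p\ne0$. By averaging over translates, some half-open axis-parallel square of side $L$ contains the centres of $k$ copies, where $\sigma(k-\rho L^2)\ge-1$.

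- If $\mathbf p=0$, repeat these copies by the lattice $(L+4\sigma)\mathbb Z^2$.
- If $\mathbf p\ne0$, take all copies centred in the horizontal strip spanned by the square, and repeat them vertically with period $L+4\sigma$.

Since $K\subset2B$, the result is again a packing or covering. It is invariant under a lattice containing $\mathbf p$, and
$$\sigma(N/D-\rho)\ge-o(1)\qquad(L\to\infty).$$
Proposition 5 now gives $\sigma(1/A-\rho)\ge0$. These are the two density bounds.

Now suppose there are $\mathbf p$-invariant arrangements with $\rho\to1/A$. The same construction gives lattice-periodic, $\mathbf p$-invariant arrangements with $E_j/D_j\to0$. Let $\mathcal H_j$ be their hexagon packings from Proposition 5.

Define $f_j$ to be $\big||W|-A\big|$ on the interior of each $W\in\mathcal H_j$, and $1$ elsewhere. By properties 2 and 3, its mean value $m_j$ tends to zero. Choose $R_j\to\infty$ with $R_j^2m_j\to0$. By averaging, we can translate $\mathcal H_j$ so that
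$$\int_{R_jB}f_j\le\pi R_j^2m_j\longrightarrow0 .$$

By property 2, a bounded region meets a uniformly bounded number of hexagons. Blaschke's selection theorem and a diagonal argument give a locally convergent subsequence. Its limit is a locally finite, $\mathbf p$-invariant packing of convex polygons with at most six sides.

The uncovered set of the limit is open and has area zero, so the limit is a tiling. Every tile has area $A$, and it contains, or is contained in, a copy of $K$. Every tile is therefore congruent to a minimal, respectively maximal, hexagon of $K$. ∎

## 3. Wang tiles as hexagons of equal area

**Lemma 6.** For every Wang set $\Sigma$ there is an integer $M$ with the following property. Arbitrarily close to a fixed regular hexagon there are convex hexagons $H_1,\dots,H_M$, with rational vertices and equal areas, such that:

1. Every $\Sigma$-tiling gives a tiling by translates of the $H_t$.
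2. Every tiling by congruent copies of the $H_t$ gives a $\Sigma$-tiling. If the former has a period, so does the latter.

*Proof.* **Construction.** Take a rational $d\in(1.7,1.8)$ close to $\sqrt3$. For $z\in\mathbb Z^2$ put
$$m(z)=z_1(d,3)+z_2(-d,3).$$
The *post* at $z$ is the segment with endpoints $m(z)\pm(0,1)$. Join its top to the bottoms of the posts at $z+(1,0)$ and $z+(0,1)$ by segments called *links*.

This produces a honeycomb whose faces are translates of the hexagon with vertices $(\pm d,\pm1)$ and $(0,\pm2)$. The posts at the bottom, right, top and left of a face have indices
$$z,\quad z+(1,0),\quad z+(1,1),\quad z+(0,1).$$
Thus faces correspond to $2\times2$ blocks of $\mathbb Z^2$.

A *label* is an element of $\Sigma\times(\mathbb Z/3)^2$. Enumerate the labels, and assign the *tilt* $\tau2^j$ to the $j$-th label. Here $\tau>0$ is rational and so small that all tilts are below $0.01$. To tilt a post by $s$ means to move its endpoints to $m(z)\pm(s,1)$.

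A *type* is a legal $2\times2$ block together with its position modulo $3$. Let $M$ be the number of types. A type determines four labels, with tilts $s_0,s_1,s_2,s_3$ in the order above. Its hexagon has vertices
$$(s_0,-2),\ (d-s_1,-1),\ (d+s_1,1),\ (-s_2,2),\ (-d+s_3,1),\ (-d-s_3,-1).$$

The horizontal chords at heights $\pm1$ have lengths $2d\pm(s_1-s_3)$. The middle trapezoid therefore has area $4d$, and the two remaining triangles have total area $2d$. So every hexagon has area $6d$. All angles lie strictly between $\pi/2$ and $\pi$. The hexagons tend to a regular hexagon as $d\to\sqrt3$ and $\tau\to0$.

Given a $\Sigma$-tiling, tilt each post according to its symbol and its position modulo $3$. The order of the vertices on each horizontal line is preserved, so the faces still tile. This proves assertion 1.

**Side lengths.** A post of tilt $s$ has squared length $4+4s^2$. A link between posts of tilts $s,s'$ has squared length
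$$1+(d-s-s')^2\quad\text{or}\quad 1+(d+s+s')^2,$$
according as their indices differ by $(1,0)$ or $(0,1)$. Since $d^2\ne3$, we can take $\tau$ so small that

$$\text{no post has the same length as a link.}\tag{7}$$

A sum of two distinct powers of $2$ determines both powers. Hence the length of a side determines which of the three kinds of side it is, together with its label or unordered pair of labels.

Let $\mathbb T$ be the torus obtained from the untilted honeycomb by reducing indices modulo $3$. Its edge graph $G$ is simple, cubic and bipartite. By the preceding paragraph, a side length determines an edge of $G$ and the symbols of the posts at both ends of that edge. In particular, the six side lengths of a hexagon are distinct. They determine its type and identify it with a face of $\mathbb T$.

**Decoding.** Consider any tiling by congruent copies of these hexagons. Angles in $(\pi/2,\pi)$ cannot sum to $\pi$, and only three of them can sum to $2\pi$. So the tiling is edge-to-edge, with three tiles at every vertex.

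The three edges at a vertex correspond to three edges of $G$. Any two of these are consecutive on a face, so they are distinct and adjacent. Since $G$ is simple and has no triangles, they are the three edges at one vertex of $G$. The three tiles correspond to the three faces at that vertex.

The identifications of tiles with faces therefore fit together into a cellular map $\mathbb R^2\to\mathbb T$. It maps each open vertex star homeomorphically onto an open vertex star, so it is a covering map. Since $\mathbb R^2$ is simply connected, the map lifts to an isomorphism of the tiling with the original honeycomb.

Assign to $z\in\mathbb Z^2$ the symbol read from the length of the edge corresponding to its post. We check that the four symbols around a face are those of the tile's type. For the left and right posts this is immediate, as they are sides of the tile. For the top or bottom post, take a link of the tile that meets the post. The tile across this link has the post as a side, and the common link length forces both tiles to assign it the same symbol. Hence all $2\times2$ blocks are legal, and we have a $\Sigma$-tiling.

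A period of the hexagon tiling preserves side lengths. It therefore acts on the cells as a nontrivial deck transformation, that is, as a shift by a nonzero element of $3\mathbb Z^2$. This shift preserves the symbols. ∎

## 4. A disc with prescribed extremal hexagons

Fix $M\ge1$, put $m=6M$, and let $0<\varepsilon<1/m^2$. For $t=1,\dots,M$ define two regular hexagons, with $k=0,\dots,5$:

- $R_t^+$ is circumscribed about $(1-\varepsilon)B$, with outer normals at the angles $2\pi t/m+k\pi/3$.
- $R_t^-$ is inscribed in $(1+\varepsilon)B$, with vertices at the angles $(2t+1)\pi/m+k\pi/3$.

**Lemma 7.** Let $H_t^\pm$ be convex hexagons sufficiently close to $R_t^\pm$. Suppose that all $H_t^+$ have the same area and that all $H_t^-$ have the same area. Then there is a convex disc $K$ whose minimal hexagons are exactly the $H_t^+$ and whose maximal hexagons are exactly the $H_t^-$. Its support function $h$ is a trigonometric polynomial of degree at most $2m$, with $h+h''>0$ and $|h-1|<2\varepsilon$.

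*Proof.* Put $e(\theta)=(\cos\theta,\sin\theta)$. If $h+h''>0$, then $h$ is the support function of a convex disc $K_h$ with positive curvature. Its boundary is parametrised by
$$y_h=he+h'e',\qquad y_h'=(h+h'')e'.$$

**The unperturbed disc.** Let $h_0=1-\varepsilon\cos m\theta$. Then $h_0+h_0''>0$, and $K_0=K_{h_0}$ lies between $(1-\varepsilon)B$ and $(1+\varepsilon)B$.

A hexagon containing $K_0$ contains $(1-\varepsilon)B$, so its area is at least $|R_t^+|$. Equality requires it to be regular and circumscribed about that disc, with $h_0=1-\varepsilon$ at its six normals. Hence the minimal hexagons of $K_0$ are exactly the $R_t^+$. In the same way, its maximal hexagons are exactly the $R_t^-$.

For $\boldsymbol\theta=(\theta_1,\dots,\theta_6)$ near the angles $\boldsymbol\theta^0$ of $R_t^+$, let $F_h^+(\boldsymbol\theta)$ be the area bounded by the six corresponding support lines of $K_h$. Near the angles of $R_t^-$, let $F_h^-(\boldsymbol\theta)$ be the area of the hexagon with vertices $y_h(\theta_k)$. These functions are smooth in $\boldsymbol\theta$ and in the coefficients of $h$, for $h$ near $h_0$. We show that the extrema for $h_0$ are nondegenerate.

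Start with six lines tangent to $(1-\varepsilon)B$, with normal angles $\theta_k$, and push them outwards until they support $K_0$. The side lengths stay bounded below. So there are constants $c_1,c_2>0$, depending on $m$ and $\varepsilon$, with
$$F_{h_0}^+(\boldsymbol\theta)\ge|R_t^+|+c_1\sum_k\big(h_0(\theta_k)-1+\varepsilon\big)\ge|R_t^+|+c_2|\boldsymbol\theta-\boldsymbol\theta^0|^2 .$$
The Hessian of $F_{h_0}^+$ at $\boldsymbol\theta^0$ is therefore positive definite.

Similarly, pushing six vertices radially out to the circle of radius $1+\varepsilon$ gives, for some $c_3>0$,
$$F_{h_0}^-(\boldsymbol\theta)\le|R_t^-|-c_3\sum_k\big(1+\varepsilon-|y_{h_0}(\theta_k)|\big).$$
At a maximum of $h_0$, the second derivative of $|y_{h_0}|^2$ is $2h_0''(h_0+h_0'')<0$. So the Hessian of $F_{h_0}^-$ is negative definite at the angles of $R_t^-$.

Consequently there are fixed small balls around these $2M$ angle vectors on which $F_h^+$ is strictly convex, respectively $F_h^-$ is strictly concave, for all $h$ near $h_0$. Each ball contains at most one critical point.

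**Interpolation.** We impose two conditions on $h$ for each side of each $H_t^+$ and for each vertex of each $H_t^-$.

- For a side of $H_t^+$, let $q$ be its midpoint and $\theta$ its outer normal angle.
- For a vertex $q$ of $H_t^-$, let $e(\theta)$ be the unit normal of the chord joining the two adjacent vertices, directed towards $q$.

In both cases we require $y_h(\theta)=q$, that is,
$$h(\theta)=q\cdot e(\theta),\qquad h'(\theta)=q\cdot e'(\theta). \tag{8}$$

There are $2m$ nodes $\theta$, close to the $2m$ distinct multiples of $\pi/m$. Add the condition $h(\pi/2m)=h_0(\pi/2m)$. We then have $4m+1$ linear conditions on the $(4m+1)$-dimensional space of trigonometric polynomials of degree at most $2m$.

A nonzero polynomial in this space has at most $4m$ zeros modulo $2\pi$, counted with multiplicity. Hence there is a unique solution $h$, and it depends continuously on the hexagons. For $H_t^\pm=R_t^\pm$ the solution is $h_0$. So $h$ is as close to $h_0$ as we wish. In particular $h+h''>0$ and $|h-1|<2\varepsilon$. Put $K=K_h$.

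By (8), we have $H_t^-\subset K\subset H_t^+$. If the $k$-th side of a circumscribed hexagon has length $\ell_k$ and midpoint $q_k$, then integrating its normal velocity gives
$$\frac{\partial F_h^+}{\partial\theta_k}=\ell_k\big(h'(\theta_k)-q_k\cdot e'(\theta_k)\big).$$
Also,
$$\frac{\partial F_h^-}{\partial\theta_k}=\tfrac12\det\big(y_h'(\theta_k),\;y_h(\theta_{k+1})-y_h(\theta_{k-1})\big).$$
By construction these derivatives vanish at $H_t^+$ and $H_t^-$, respectively. So these hexagons are the unique critical points in their balls.

**Global extremality.** The functions $a(\cdot)$ and $b(\cdot)$ are continuous. By compactness, when $h$ is close enough to $h_0$, every minimal hexagon of $K$ is close to some $R_t^+$. Its sides must support $K$, so it gives a critical point of $F_h^+$ in the corresponding ball. It therefore equals $H_t^+$. A minimal hexagon exists and all $H_t^+$ have the same area, so all of them are minimal.

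The vertices of a maximal hexagon must lie on $\partial K$, and the same argument applies to $F_h^-$. ∎

## 5. Proofs of the main theorems

*Proof of Theorem 3.* Let $M$ be given by Lemma 6. Fix $\varepsilon<1/(6M)^2$, as small as desired, with
$$\frac{1+2\varepsilon}{1-2\varepsilon}\le1+\varepsilon_0 .$$
Then choose the hexagons $H_t$ of Lemma 6 very close to regular. Rotations with rational matrices are dense among all rotations. We can therefore choose such rotations $g_t^\pm$ and two positive rationals $\lambda^\pm$ so that the hexagons
$$H_t^\pm=\lambda^\pm g_t^\pm H_t$$
satisfy the hypotheses of Lemma 7. Let $K$ be the resulting disc. Theorem 4 applies to it. Put
$$P=\bigcap_tH_t^+,\qquad Q=\operatorname{conv}\bigcup_tH_t^-,\qquad a=|H_1^+|,\qquad b=|H_1^-|.$$
These data are rational. Moreover $Q\subset K\subset P$, $a=a(K)$ and $b=b(K)$.

We pass between $K$ and the polygons by a standard sandwich argument; compare [8, Section 3].

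Let $C\in\{K,P\}$. A $\mathbf p$-invariant packing of $C$ gives a $\mathbf p$-invariant packing of $K$ with the same number of copies per unit area. So Theorem 4 gives $\delta(C)\le|C|/a$.

If a $\Sigma$-tiling exists, Lemma 6 gives a tiling by rotated translates of the $H_t^+$. Each tile has area $a$ and contains a copy of $C$. Hence $\delta(C)=|C|/a$, and this density is attained.

Conversely, suppose $\delta(C)=|C|/a$. Theorem 4 with $\mathbf p=0$ gives a tiling by congruent copies of the $H_t^+$, and Lemma 6 gives a $\Sigma$-tiling.

If a packing of density $|C|/a$ has a period $\mathbf p$, apply Theorem 4 with this $\mathbf p$. The resulting hexagon tiling has a period, and so does the resulting $\Sigma$-tiling. This proves assertion 1.

Now let $C\in\{K,Q\}$. A $\mathbf p$-invariant covering by $C$ enlarges to a $\mathbf p$-invariant covering by $K$, with no more copies per unit area. A tiling by the $H_t^-$ gives a covering by $C$ of density $|C|/b$. The same argument therefore proves assertion 2.

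It remains to compute suitable $P,Q,a,b$. Fix a rational value of $\varepsilon_0$ once and for all. Enumerate the rational parameters $d,\tau,\lambda^\pm,g_t^\pm$, and test two conditions:

- We have $1.7<d<1.8$, all tilts lie in $(0,0.01)$, and (7) holds.
- There is a positive trigonometric polynomial $h$ of degree at most $12M$, with $h+h''>0$ and $\max h\le(1+\varepsilon_0)\min h$, such that the minimal and maximal hexagons of $K_h$ are exactly the $H_t^+$ and the $H_t^-$.

The first test consists of finitely many comparisons of rationals. The second is a first-order sentence over the real field with rational coefficients. Indeed, $h$ is a polynomial in the unit vector $e$, the disc is $\{y: y\cdot e\le h(e)\text{ for all }|e|=1\}$, and a hexagon is described by its vertices. Such sentences are decidable by Tarski's theorem [12].

We have shown that some parameters pass both tests, so the enumeration stops. The proof of assertions 1 and 2 applies to any parameters that pass. ∎

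We use two theorems of Berger [1]; see also [5, Chapter 11]. First, it is undecidable whether a Wang set admits a tiling. Second, there is a Wang set that admits a tiling but no tiling with a period. (For Wang sets, the existence of a tiling with one period is equivalent to the existence of a doubly periodic tiling.)

*Proof of Theorem 1.* Apply Theorem 3 to a Wang set that tiles, but never with a period. Since it tiles,
$$\delta(K)=\frac{|K|}{a},\qquad \vartheta(K)=\frac{|K|}{b},\qquad \delta(P)=\frac{|P|}{a},\qquad \vartheta(Q)=\frac{|Q|}{b}.$$
Since none of its tilings has a period, no arrangement attaining one of these densities has a period. ∎

*Proof of Theorem 2.* A Wang set with no legal $2\times2$ block does not tile. For any other Wang set, compute $P,Q,a,b$ as in Theorem 3. The set tiles if and only if $\delta(P)\ge|P|/a$, and also if and only if $\vartheta(Q)\le|Q|/b$. Both thresholds are rational. An algorithm for either question would contradict Berger's undecidability theorem. ∎
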